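\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\step}[2]{\par\medskip\noindent(#1) {\em #2}\par\medskip\noindent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Excluding a minor bounds the Colin de Verdi\`ere number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every graph with no $K_t$ minor has Colin de Verdi\`ere number $O(t^2)$. Hence this number is bounded on a minor-closed class
if and only if the class omits some graph. We also determine the classes of connected graphs on which the second eigenvalue of a
Schr\"odinger matrix has bounded multiplicity.
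\end{abstract}

\section{Introduction}

All graphs here are finite and simple, and logarithms have base two. A set of vertices is {\em connected} if it is nonempty and induces a
connected subgraph. The {\em Hadwiger number} $h(G)$ is the largest $t$ such that $K_t$ is a minor of $G$.

There are two classical minor-monotone measures of how far a graph is from being planar. One is its genus, and Robertson and
Seymour~\cite{RS} found what makes the genus large. For $i\le 2$, their {\em $(k,i)$-Kuratowski graphs} consist of $k$ graphs, each
$K_5$ or $K_{3,3}$, glued along $i$ common vertices (with no edge kept between these vertices); and for $i=3$ they take $K_{3,k}$.
They showed:

\begin{thm}\label{RS}
A minor-closed class has bounded genus if and only if, for some $k$, it contains no $(k,i)$-Kuratowski graph with $0\le i\le 3$.
\end{thm}

This paper answers the same question for the other measure, which is spectral. A {\em Schr\"odinger matrix} for $G$ is a real symmetric
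matrix $M$, indexed by $V(G)$, such that for distinct $u,v$ we have $M_{uv}<0$ if $u,v$ are adjacent and $M_{uv}=0$ if not. The diagonal is
unrestricted. We call $M$ {\em admissible} if it has exactly one negative eigenvalue, counted with multiplicity. It has the
{\em strong Arnold property} if there is no nonzero symmetric matrix $A$ with $MA=0$ such that $A_{uv}=0$ whenever $u,v$ are equal or adjacent.
The {\em Colin de Verdi\`ere number} $\mu(G)$ is the largest corank of an admissible matrix for $G$ with the strong Arnold property.

Colin de Verdi\`ere~\cite{CdV} proved that $\mu$ is minor-monotone, and that $\mu(G)\le 3$ exactly when $G$ is planar. Lov\'asz and
Schrijver~\cite{LS98} completed the proof that $\mu(G)\le 4$ exactly when $G$ has a linkless embedding. Since $\mu(K_t)=t-1$, we have
$\mu(G)\ge h(G)-1$. In the other direction, the following is known:

\begin{thm}\label{genus}
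If $G$ can be drawn in a surface of Euler genus $g$, then $\mu(G)\le 2g+3$.
\end{thm}

This comes from the work of Cheng~\cite{Cheng} and Besson~\cite{Besson} on eigenvalue multiplicities of surfaces. S\'evennec~\cite{Sev}
improved it by a factor of about two, and there is a combinatorial proof by Lanuel, Lazarus and Pendavingh~\cite{LLP}.
But large genus does not force large $\mu$, since the graphs in \ref{RS} have bounded $\mu$. We will show that complete
graphs are the only obstructions:

\begin{thm}\label{main}
If $G$ has no $K_t$ minor, then $\mu(G)\le 2^{17}t^2$. In particular, a minor-closed class has bounded Colin de Verdi\`ere number if and only if it
is not the class of all graphs.
\end{thm}

As far as we know, $\mu(G)$ had not previously been bounded by any function of $h(G)$. A graph of Euler genus $g$ has Hadwiger number
$O(\sqrt{g+1})$, so \ref{main} contains \ref{genus}, up to a constant factor. The {\em size} of the second Laplacian eigenvalue of a graph with an
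excluded minor has been bounded by Biswal, Lee and Rao~\cite{BLR} and by Kolbe and Spalding-Jamieson~\cite{KS}. For its {\em multiplicity}, there are
bounds under hypotheses on volume growth, due to Lee and Makarychev~\cite{LM} and to Lin, Lippner, Mangoubi and Yau~\cite{LLMY}.

The proof gives more when the excluded minor is sparse. Statement \ref{main} is the case $n=\Delta=t$ of:

\begin{thm}\label{sparse}
Let $J$ be a graph with $n$ vertices and maximum degree at most $\Delta$, where $1\le \Delta\le n$. If $G$ has no $J$ minor, then
$\mu(G)\le 2^{17}n\Delta\log(2n/\Delta)$.
\end{thm}

A graph with $m\ge 2$ edges and no isolated vertex is a minor of a graph with $2m$ vertices and maximum degree at most three. So excluding it gives
$\mu=O(m\log m)$. For example, excluding any one $(k,i)$-Kuratowski graph gives $\mu=O(k\log k)$.

We can also say what happens without the strong Arnold property, and here $k$-fold sums reappear. Let $G$ be connected, with at least two vertices.
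Let $m(G)$ be the largest corank of an admissible matrix for $G$. Equivalently, $m(G)$ is the largest multiplicity of the second smallest eigenvalue of a
Schr\"odinger matrix for $G$. Let $s(G)$ be the largest $k$ such that, for some nonempty $S\subseteq V(G)$, there are $k$ components of
$G\setminus S$ that each contain a neighbour of every vertex in $S$.

\begin{thm}\label{mult}
For every connected graph $G$ with at least two vertices,
$$\max(h(G),s(G))-1\le m(G)\le s(G)+2^{17}(h(G)+1)^2.$$
\end{thm}

Since $s(G)$ is at most the maximum degree, this applies to ordinary spectra. If $G$ is connected, with maximum degree $r$ and no $K_t$ minor, then the
second largest eigenvalue of its adjacency matrix has multiplicity at most $r+2^{17}t^2$, and so does the second smallest eigenvalue of its Laplacian.

The proofs of \ref{genus} are topological, and start from the fact that suitable null vectors are positive on a connected set of vertices.
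Van der Holst, Laurent and Schrijver~\cite{HLaS} isolated this property. They defined $\lambda(G)$ to be the largest dimension of a space of functions
$V(G)\to\R$ in which every nonzero $f$ has $\{v:f(v)>0\}$ connected. Pendavingh~\cite{Pen} proved that $\mu(G)\le\lambda(G)+2$, so it would be natural
to attack \ref{main} by bounding $\lambda$. That cannot be done:

\begin{thm}\label{lambda}
For every $k\ge 1$ there is a graph $G$ with no $K_8$ minor and with $\lambda(G)\ge k$.
\end{thm}

Together, \ref{main} and \ref{lambda} show that $\lambda$ is not bounded by any function of $\mu$. A polynomial gap between the two was found
by Kalu\v{z}a and Tancer~\cite{KT}.

Our proof of \ref{sparse} uses no topology and no structure theorem, and goes as follows. A basis of the null space assigns a vector to each vertex, and we
project these vectors to the unit sphere, as Lov\'asz and Schrijver did for planar graphs~\cite{LS99}. We choose the basis so that the energy of this map is spread
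equally over all directions, adapting the isotropic position used by Forster~\cite{For}. The result behaves like an expander, in which
a short path can be deleted at small cost. We then build the minor one branch set at a time. That scheme comes from Alon, Seymour and
Thomas~\cite{AST} and Plotkin, Rao and Smith~\cite{PRS}, and the idea of saving a logarithm by using a random walk is due to Krivelevich and
Nenadov~\cite{KN}.

\section{From matrices to frames}

We will use the Perron--Frobenius theorem in this form: the smallest eigenvalue of a Schr\"odinger matrix for a connected graph is simple, and it is the
unique eigenvalue with an everywhere positive eigenvector.

A nonzero function $f:V(G)\to \R$ is {\em split} if no edge $uv$ has $f(u)f(v)<0$. Our first task is to get rid of split null vectors. The description of
them in the next proof is known (see~\cite{HLS}).

\begin{thm}\label{split}
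Let $G$ be connected, with at least two vertices, and let $M$ be an admissible matrix for $G$ of corank $k$. Then $\ker M$ has a subspace of dimension
at least $k-s(G)+1$ that contains no split function. If $M$ has the strong Arnold property, there is such a subspace of dimension at least $k-2$.
\end{thm}
\Proof
Let $z$ be a positive eigenvector for the negative eigenvalue. Let $f\in\ker M$ be split, and let $C_1,\ldots,C_r$ be the vertex sets of the components of the
subgraph induced on its support. Then $f$ has constant sign on each $C_i$, and $r\ge 2$ since $z^Tf=0$. Let $p_i$ be the function that vanishes outside $C_i$,
is proportional to $f$ on $C_i$, and satisfies $z^Tp_i=1$. It is positive on $C_i$, and $Mp_i$ vanishes on $C_i$. By the Perron--Frobenius theorem for the
principal submatrix on $C_i$, the function $p_i$ depends only on $C_i$.

We have $p_i^TMp_j=0$ for all $i,j$. Since $p_i-p_j\in z^\perp$, and $M$ is positive semidefinite on the invariant subspace $z^\perp$, it follows
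that $Mp_i=Mp_j$. But $Mp_i$ is nonzero at precisely the vertices outside $C_i$ that have a neighbour in $C_i$. So this set of vertices is the same for
all $i$. It is nonempty as $G$ is connected, and hence $r\le s(G)$. If $r\ge 4$, put $x=p_1-p_2$ and $y=p_3-p_4$; then the matrix $xy^T+yx^T$ shows that $M$
does not have the strong Arnold property.

Now $f$ lies in the span of $p_1-p_2,\ldots,p_1-p_r$, which depends only on the support of $f$. So the split members of $\ker M$ lie in finitely many subspaces
of dimension at most $s(G)-1$, and of dimension at most two if $M$ has the strong Arnold property. A generic subspace of $\ker M$ of complementary dimension
meets each of them only in zero. This proves \ref{split}.~\bbox

Let $H$ be a graph with a weight $c_{uv}>0$ on each edge $uv$, and a weight $\pi(v)\ge 0$ on each vertex $v$. We put $c_{uv}=0$ when $uv$ is not an edge.
For $f,g:V(H)\to\R$, write
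$$\ip{f}{g}=\sum_{v}\pi(v)f(v)g(v),\qquad \En(f,g)=\sum_{uv\in E(H)}c_{uv}(f(u)-f(v))(g(u)-g(v)),$$
and $\|g\|^2=\ip{g}{g}$ and $\En(g)=\En(g,g)$. For vectors in $\R^d$ we write $x\cdot y$ and $|x|$.
A {\em $d$-frame} on $H$ consists of such weights, with $\pi$ positive and summing to one, and a unit vector $F(v)\in\R^d$ for each vertex $v$, such that
\begin{itemize}
\item[(F1)] $\sum_u c_{uv}(F(v)-F(u))=\pi(v)F(v)$ for every vertex $v$;
\item[(F2)] $\En(g)\ge \|g\|^2$ for every $g$ with $\ip{g}{1}=0$; and
\item[(F3)] $\sum_v\pi(v)(F(v)\cdot x)^2=1/d$ for every unit vector $x\in\R^d$.
\end{itemize}
Taking the dot product of (F1) with $F(v)$ gives
\begin{itemize}
\item[(F4)] $\pi(v)=\frac12\sum_u c_{uv}|F(u)-F(v)|^2$ for every vertex $v$.
\end{itemize}

\begin{thm}\label{getframe}
Let $M$ be an admissible matrix for $G$, and let $N$ be a subspace of $\ker M$, of dimension $d\ge 1$, containing no split function. Then some minor of $G$ has a
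$d$-frame.
\end{thm}
\Proof
Choose $U:V(G)\to\R^d$ whose coordinate functions form a basis of $N$. For each real $d\times d$ matrix $A$, let $\rho_A(v)=|AU(v)|$, and let
$\Phi(A)=-\rho_A^TM\rho_A$.

\step{1}{$\Phi(A)>0$ for every $A\ne 0$.}
The coordinate functions of $AU$ belong to $\ker M$, so $\sum_{u,v}M_{uv}\,AU(u)\cdot AU(v)=0$. Adding this to $\Phi(A)$ cancels the diagonal terms, and gives
$$\Phi(A)=2\sum_{uv\in E(G)}|M_{uv}|\,\bigl(|AU(u)|\,|AU(v)|-AU(u)\cdot AU(v)\bigr).$$
Every term is nonnegative. If they all vanish, then for each edge $uv$ the vectors $AU(u),AU(v)$ are nonnegative multiples of a common vector. Then every coordinate
function of $AU$ is either split or zero. These functions belong to $N$, so they are all zero, and $A=0$. This proves (1).

\medskip
As $\Phi$ is continuous and homogeneous of degree two, (1) implies that $\Phi(A)$ tends to infinity with the norm of $A$. So $\Phi$ has a minimum on the set of
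matrices of determinant one. By changing the basis we may assume that this minimum is at the identity $I$, and by scaling $U$ that $\Phi(I)=1$.
Write $\rho=\rho_I$ and $W=\{v:\rho(v)>0\}$. For vertices $v$ and edges $uv$ of $G[W]$, define
$$F(v)=U(v)/\rho(v),\qquad \pi(v)=-\rho(v)(M\rho)(v),\qquad c_{uv}=-M_{uv}\rho(u)\rho(v).$$
Thus $\sum_{v\in W}\pi(v)=1$.

\step{2}{These satisfy {\rm (F1)--(F4)} on $G[W]$, and $\pi\ge 0$.}
For $v\in W$ we have
$$\sum_{u\in W}M_{uv}\rho(u)\rho(v)F(u)=0,\qquad \sum_{u\in W}M_{uv}\rho(u)\rho(v)F(v)=-\pi(v)F(v),$$
the first because $MU=0$. Subtracting gives (F1). Hence (F4) holds, and $\pi\ge 0$.

For $g:W\to\R$, extend the product $\rho g$ by zero to $V(G)$. Expanding, we find that
$$(\rho g)^TM(\rho g)=\En(g)-\|g\|^2 .$$
This form takes the value $-1$ at the constant function $1$. If $g$ violated (F2), the form would be negative definite on the span of $1$ and $g$, which is impossible since $M$ is admissible.

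Finally, let $B$ be a symmetric matrix of trace zero. Then $e^{\tau B}$ has determinant one for all real $\tau$. At $\tau=0$, the derivative of $|e^{\tau B}U(v)|$
is $\rho(v)\,F(v)\cdot BF(v)$ if $v\in W$, and zero otherwise. So the derivative of $\Phi(e^{\tau B})$ there is $2\sum_{v\in W}\pi(v)\,F(v)\cdot BF(v)$, and this must be zero.
Hence $\sum_{v\in W}\pi(v)F(v)F(v)^T$ is a multiple of $I$. Its trace is one, and so (F3) holds. This proves (2).

\medskip
It remains to make $\pi$ positive. Contract all edges $uv$ of $G[W]$ with $F(u)=F(v)$. Add the weights of vertices that are identified, delete loops,
and replace parallel edges by one edge carrying their total weight. Then (F1) is preserved, by summing over the identified vertices; (F2) is preserved, since we have
only restricted it to a subspace of functions; and (F3) is unchanged. By (F4), a vertex now has weight zero if and only if it is isolated. Deleting the isolated vertices
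leaves a $d$-frame. This proves \ref{getframe}.~\bbox

The next two sections are devoted to the following.

\begin{thm}\label{framethm}
Let $J$ be a graph with $n$ vertices and maximum degree at most $\Delta$, where $1\le\Delta\le n$. If $H$ has a $d$-frame with
$d\ge 120000\,n\Delta\log(2n/\Delta)$, then $J$ is a minor of $H$.
\end{thm}

Let us first see that it implies the main results.

\bigskip
\noindent{\bf Proof of \ref{sparse}, assuming \ref{framethm}.}\ \
A graph with no edges has $\mu\le 1$, and for any other graph, $\mu$ is the maximum of its values on the components~\cite{HLS}. So we may assume that $G$ is connected,
and that $\mu(G)\ge 3$. By \ref{split} and \ref{getframe}, some minor of $G$ has a $d$-frame with $d\ge\mu(G)-2$. By \ref{framethm},
$$\mu(G)<120000\,n\Delta\log(2n/\Delta)+2\le 2^{17}n\Delta\log(2n/\Delta).$$
This proves \ref{sparse}, and hence \ref{main}.~\bbox

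\noindent{\bf Proof of \ref{mult}, assuming \ref{framethm}.}\ \
The upper bound follows in the same way from the first assertion of \ref{split}, taking $J$ complete and $n=\Delta=h(G)+1$. Also $m(G)\ge\mu(G)\ge h(G)-1$.

Let $k=s(G)$, let $S$ be as in the definition of $s(G)$, and let $C_1,\ldots,C_k$ be the vertex sets of the corresponding components. Let $R$ be the set of vertices in no $C_i$.
We define a Schr\"odinger matrix $M$. On each $C_i$ it is the Laplacian of $G[C_i]$. For each $v\in S$ and each $i$, the entries for the edges between $v$ and $C_i$ are negative and sum to $-1$.
Each remaining edge has entry $-1$, and the diagonal entries on $R$ are all equal to a large number $K$.

Let $p_i$ be the indicator function of $C_i$. Then $-Mp_i$ is the indicator function of $S$ for each $i$, so $M$ has corank at least $k-1$. Since $p_1^TMp_1=0$ and $Mp_1\ne 0$,
the matrix $M$ has a negative eigenvalue. Now let $f$ sum to zero on $S$. Adding multiples of the $p_i$ to $f$ does not change $f^TMf$, so we may arrange that $f$ also sums to zero on each $C_i$.
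The Laplacians are positive definite on functions with sum zero; so for large enough $K$, independent of $f$, we have $f^TMf\ge 0$. Thus the form of $M$ is nonnegative on a hyperplane,
and $M$ is admissible. This proves \ref{mult}.~\bbox

\section{Deleting vertices from a frame}

Throughout this section and the next, $H$ is a graph with a fixed $d$-frame, and $V=V(H)$. The {\em length} of an edge $uv$ is $|F(u)-F(v)|$, which is at most two.
Lengths of paths, and distances, will always refer to these edge lengths. A {\em patch} is a set of the form $\{v\in V:F(v)\cdot x\ge 1/2\}$, where $x$ is a unit vector.
When $x=F(u)$ we call it the patch {\em at $u$}; it consists of the vertices $v$ with $|F(v)-F(u)|\le 1$.

We need two measures of the size of a set $X\subseteq V$. Its {\em capacity} is
$$\capa(X)=\min\{\En(g)+\|g\|^2:\ g\ge 1\text{ on }X\},$$
and its Dirichlet eigenvalue is
$$\beta(X)=\min\{\En(g):\ \|g\|=1,\ g=0\text{ on }X\},$$
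where $\beta(V)=\infty$. Both are monotone under inclusion. Since $\En(|g|)\le\En(g)$, if $X\ne V$ then the second minimum is attained by a nonnegative function $\phi$,
which we call a {\em ground state} for $X$. It satisfies $\En(\phi,g)=\beta(X)\ip{\phi}{g}$ for every $g$ that vanishes on $X$.

\begin{thm}\label{capacity}
The following hold:
\begin{itemize}
\item $\capa(X\cup Y)\le\capa(X)+\capa(Y)$ for all $X,Y\subseteq V$;
\item if $\capa(X)\le 1/16$ then $\beta(X)\le 1/8$;
\item every patch has capacity at most $8/d$; and
\item the vertices of a path of length $\ell$ can be covered by at most $\ell+1$ patches.
\end{itemize}
\end{thm}
\Proof
For the first statement, take the pointwise maximum of optimal functions for $X$ and $Y$. For the second, let $g$ attain $\capa(X)$, and let $f=\max(1-g,0)$.
Then $f$ vanishes on $X$, and $\En(f)\le 1/16$, and $\|f\|\ge\ip{f}{1}\ge 1-\|g\|\ge 3/4$; so $\beta(X)\le 1/9$.
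For the third, let $g(v)=2F(v)\cdot x$. Then $\En(g)=\|g\|^2=4/d$, by (F1) and (F3).
For the fourth, group the vertices by the integer part of their distance along the path from one end. Each group lies in the patch at any of its members.
This proves \ref{capacity}.~\bbox

If $\phi$ is a ground state, the {\em $\phi$-mass} of a set $Y$ is $\sum_{v\in Y}\pi(v)\phi(v)^2$. The next result says that deleting a set
on which $\phi$ is substantial must increase $\beta$.

\begin{thm}\label{compare}
Let $X\subseteq Y\subseteq V$ with $\beta(X)\le 1/2$, let $\phi$ be a ground state for $X$, and let $\delta=\beta(Y)-\beta(X)$. Then:
\begin{itemize}
\item the $\phi$-mass of $Y$ is at most $2\delta$; and
\item if $\delta\le 1/4$, and $B\subseteq Y$, and $\phi\ge 1/2$ on $B$, then $\capa(B)\le 32\delta$.
\end{itemize}
\end{thm}
\Proof
We may assume that $Y\ne V$. Let $\psi$ be a ground state for $Y$, and write $\psi=\alpha\phi+w$, where $\ip{\phi}{w}=0$. Then $w$ vanishes on $X$, and so $\En(\phi,w)=0$.
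If $\En(w)<\|w\|^2$, then $\En(g)<\|g\|^2$ for all nonzero $g$ in the two-dimensional span of $\phi$ and $w$. Some such $g$ has $\ip{g}{1}=0$, contrary to (F2). So $\En(w)\ge\|w\|^2$.
As $\alpha^2+\|w\|^2=1$, we obtain
$$\delta=\En(w)-\beta(X)\|w\|^2\ge \En(w)/2\ge\|w\|^2/2 .$$
In particular $\alpha^2\ge 1-2\delta$. Since $\psi$ vanishes on $Y$, the Cauchy--Schwarz inequality shows that $\alpha^2=\ip{\phi}{\psi}^2$ is at most the $\phi$-mass of $V\setminus Y$.
This proves the first statement.

For the second, we have $\alpha^2\ge 1/2$. The function $-2w/\alpha$ agrees with $2\phi$ on $Y$, and so is at least one on $B$. Hence
$\capa(B)\le 4(\En(w)+\|w\|^2)/\alpha^2\le 32\delta$. This proves \ref{compare}.~\bbox

Next we show that the effect of deleting a set grows geometrically as we enlarge it.

\begin{thm}\label{growth}
Let $X\subseteq Y\subseteq V$ with $\beta(X)\le 1/2$. Let $Y'$ consist of $X$ and all vertices whose distance from $Y\setminus X$ in $H\setminus X$ is at most six. Then
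$$\beta(Y')-\beta(X)\ge\min\bigl(1/4,\ 4(\beta(Y)-\beta(X))\bigr).$$
\end{thm}
\Proof
Let $\phi$ be a ground state for $X$, and let $a$ be the $\phi$-mass of $Y'$. By \ref{compare}, $\beta(Y')-\beta(X)\ge a/2$. So we may assume that $a\le 1/2$, and it is enough to show that
$\beta(Y)-\beta(X)\le a/8$.

For $v\notin X$, let $D(v)$ be the distance from $v$ to $Y\setminus X$ in $H\setminus X$ (possibly infinite), and let $\theta(v)=\min(1,D(v)/4)$. Put $\theta=0$ on $X$. Then $\theta\phi$ vanishes on $Y$,
and agrees with $\phi$ outside $Y'$, so $\|\theta\phi\|^2\ge 1/2$. Expanding the term of each edge gives
$$\En(\theta\phi)=\En(\phi,\theta^2\phi)+\sum_{uv\in E(H)}c_{uv}\phi(u)\phi(v)(\theta(u)-\theta(v))^2 ,$$
and the first term on the right equals $\beta(X)\|\theta\phi\|^2$.

If an edge $uv$ contributes to the sum, then $u,v\notin X$, and one of $D(u),D(v)$ is less than four. Consequently $u,v\in Y'$, and $|\theta(u)-\theta(v)|\le|F(u)-F(v)|/4$.
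Since $\phi(u)\phi(v)\le(\phi(u)^2+\phi(v)^2)/2$, the sum is at most
$$\frac1{16}\sum_{v\in Y'}\phi(v)^2\cdot\frac12\sum_u c_{uv}|F(u)-F(v)|^2=\frac a{16},$$
by (F4). Dividing by $\|\theta\phi\|^2$, we deduce that $\beta(Y)\le\beta(X)+a/8$. This proves \ref{growth}.~\bbox

\begin{thm}\label{bulk}
Let $\beta(X)\le 1/8$, and let $\phi$ be a ground state for $X$. Then there is a connected set $K\subseteq V\setminus X$ such that $\phi>1/2$ on $K$ and $\beta(X\cup K)\ge\beta(X)+1/16$.
\end{thm}
\Proof
Let $g=\max(\phi-1/2,0)$. Then $\|g\|\ge 1/2$ and $\En(g)\le 1/8$. For each component $C$ of the subgraph induced on $\{v:\phi(v)>1/2\}$, let $g_C$ agree with $g$ on $C$ and vanish elsewhere.
Any two of these functions are orthogonal, both for $\ip{\cdot}{\cdot}$ and for $\En$. So, by (F2), at most one of them has $\En(g_C)<\|g_C\|^2$. The others have squared norms
summing to at most $\En(g)\le 1/8$. Since $\|g\|^2\ge 1/4$, some $C$ has $\|g_C\|^2\ge 1/8$. Its vertex set $K$ has $\phi$-mass at least $1/8$, and the result follows from \ref{compare}.
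This proves \ref{bulk}.~\bbox

The last lemma of this section supplies a connected set of small capacity that avoids $X$, and is likely to meet any set whose deletion would increase $\beta$ appreciably.

\begin{thm}\label{walk}
Let $\beta(X)\le 1/8$, and let $T\ge 1$ be an integer. Then there is a random connected set $Q\subseteq V\setminus X$ such that
\begin{itemize}
\item for every $A\subseteq V$, the probability that $Q\cap A=\emptyset$ is at most $e^{-T(\beta(X\cup A)-\beta(X))}$; and
\item with probability at least $1-e^{-2T}$, the set $Q$ can be covered by $10T$ patches.
\end{itemize}
\end{thm}
\Proof
Let $(Z_s)_{s\ge 0}$ be the continuous-time random walk on $H$ that jumps from $v$ to $u$ at rate $c_{uv}/\pi(v)$, started from its stationary distribution $\pi$. Its generator is $-\mathcal L$, where
$$(\mathcal Lg)(v)=\pi(v)^{-1}\sum_u c_{uv}(g(v)-g(u)).$$
For a proper subset $Y$ of $V$, let $\mathcal L_Y$ be the principal submatrix of $\mathcal L$ on $V\setminus Y$, acting on the functions that vanish on $Y$. It is self-adjoint for $\ip{\cdot}{\cdot}$, and its smallest
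eigenvalue is $\beta(Y)$. Let $\chi_Y$ be the indicator of the event that $Z_s\notin Y$ for all $s\le T$. The walk killed on $Y$ has transition matrices $e^{-s\mathcal L_Y}$. So for any function $g$, if
$g'$ agrees with $g$ outside $Y$ and vanishes on $Y$, then
$$\Ex\bigl[g(Z_0)g(Z_T)\chi_Y\bigr]=\ip{g'}{e^{-T\mathcal L_Y}g'}\le e^{-T\beta(Y)}\|g\|^2 ,$$
with equality when $g$ is a ground state for $Y$.

Let $\phi$ be a ground state for $X$. It follows that $e^{T\beta(X)}\phi(Z_0)\phi(Z_T)\chi_X$ is a nonnegative random variable with expectation one. Use it as a density to define a new probability measure, and
let $Q=\{Z_s:0\le s\le T\}$, chosen under the new measure. Then $Q$ is connected and avoids $X$. The first statement is trivial if $X\cup A=V$, and otherwise it follows from the displayed inequality, with $g=\phi$ and $Y=X\cup A$.

For the second, let $\tau_0=0$, and let $\tau_{j+1}$ be the first time after $\tau_j$ at which the walk is outside the patch at $Z_{\tau_j}$. If $\tau_{10T}>T$, then $Q$ is covered by $10T$ patches.

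\step{1}{For the original walk, started at any vertex, $\Pr(\tau_{10T}\le T)\le e^{-5T}$.}
Start the walk at $v$, and let $f(u)=1-F(u)\cdot F(v)$. Then $f\ge 0$, and $f(v)=0$, and $f>1/2$ outside the patch at $v$. By (F1), $-(\mathcal Lf)(u)=F(u)\cdot F(v)\le 1$ for all $u$.
So Dynkin's formula gives $\Ex f(Z_{\min(s,\tau_1)})\le s$, and therefore $\Pr(\tau_1\le s)\le 2s$ for all $s\ge 0$. Hence
$$\Ex\, e^{-8\tau_1}=\int_0^\infty 8e^{-8s}\Pr(\tau_1\le s)\,ds\le 1/4 .$$
By the strong Markov property, $\Ex\, e^{-8\tau_j}\le 4^{-j}$ for all $j$. Thus $\Pr(\tau_{10T}\le T)\le e^{8T}4^{-10T}\le e^{-5T}$. This proves (1).

\medskip
Let $\chi$ be the indicator of the event $\tau_{10T}\le T$. By (1), $\Ex[\phi(Z_0)^2\chi]\le e^{-5T}$; and $\Ex[\phi(Z_T)^2]=1$. So by the Cauchy--Schwarz inequality, this event has probability at most
$e^{T/8}e^{-5T/2}\le e^{-2T}$ under the new measure. This proves \ref{walk}.~\bbox

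\section{Building the minor}

We can now prove \ref{framethm}. For convenience, here it is again:

\begin{thm}\label{framethm2}
Let $J$ be a graph with $n$ vertices and maximum degree at most $\Delta$, where $1\le\Delta\le n$, and let $L=\log(2n/\Delta)$. If $H$ has a $d$-frame with
$d\ge 120000\,n\Delta L$, then $J$ is a minor of $H$.
\end{thm}
\Proof
Suppose not. Note that $L\ge 1$, and let
$$\kappa=\frac1{16n},\qquad \eta=\frac{\kappa}{128}=\frac1{2^{11}n},\qquad T=64\Delta .$$
A {\em partial model} is a family $(B_i:i\in I)$, where $I\subseteq V(J)$, of pairwise disjoint connected subsets of $V$, each of capacity at most $\kappa$, such that $H$ has an edge between
$B_i$ and $B_j$ whenever $i,j\in I$ are adjacent in $J$. Its {\em value} is $\beta(X)-\eta|I|$, where $X=\bigcup_{i\in I}B_i$. The empty family is a partial model. Choose one of maximum value.
By \ref{capacity}, $\capa(X)\le 1/16$ and $\beta(X)\le 1/8$. Removing one set from a partial model leaves a partial model, and so
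$$\beta(X)-\beta(X\setminus B_i)\ge\eta\qquad\text{for each }i\in I.$$

Since $J$ is not a minor of $H$, there is a vertex $p\in V(J)\setminus I$. Let $I_p$ be the set of its neighbours in $I$; thus $|I_p|\le\Delta$. We will add a set for $p$ and increase the value.
For $i\in I_p$, let $X_i=X\setminus B_i$. For each integer $j\ge 0$, let $Y_{i,j}$ consist of $X_i$ and all vertices whose distance from $B_i$ in $H\setminus X_i$ is at most $6j$. Thus $X\subseteq Y_{i,j}$.

\step{1}{$\beta(Y_{i,j})-\beta(X)\ge\min(1/8,\ 4^j\eta/2)$ for all $i\in I_p$ and $j\ge 1$.}
Let $\delta=\beta(X)-\beta(X_i)$, so that $\eta\le\delta\le 1/8$. By \ref{growth}, applied to $X_i$ and each of $Y_{i,0},\ldots,Y_{i,j-1}$ in turn, we have $\beta(Y_{i,j})-\beta(X_i)\ge\min(1/4,4^j\delta)$.
Subtracting $\delta$ proves (1).

\medskip
Let $\phi$ be a ground state for $X$, and let $K$ be as in \ref{bulk}.

\step{2}{There is a connected set $P\subseteq V\setminus X$ that meets $K$, contains a vertex with a neighbour in $B_i$ for each $i\in I_p$, and can be covered by at most $695\Delta L$ patches.}
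Let $Q$ be the random set of \ref{walk}. For $i\in I_p$, let $D_i$ be the distance between $Q$ and $B_i$ in $H\setminus X_i$. If $D_i>6j$, then $Q\cap Y_{i,j}=\emptyset$.
Let $j_0=\lceil (L+5)/2\rceil$, so $j_0\le 4L$. Since $T\eta/2=2^{-L-5}\ge 4^{-j_0}$ and $T/8=8\Delta$, it follows from (1) and \ref{walk} that
$$\Pr(D_i>6j)\le\exp\bigl(-\min(8\Delta,\ 4^{j-j_0})\bigr)\qquad\text{for all integers }j\ge j_0.$$
Let $j_1$ be the least integer with $4^{j_1-j_0}\ge 8\Delta$. Then
$$\Ex\min(D_i,6j_1)\le 6j_0+6\sum_{r\ge 0}e^{-4^r}\le 24L+3\le 27L .$$
Consider the following four events:
\begin{itemize}
\item $\sum_{i\in I_p}\min(D_i,6j_1)>54\Delta L$, which has probability at most $1/2$, by Markov's inequality;
\item $D_i>6j_1$ for some $i\in I_p$, which has probability at most $\Delta e^{-8\Delta}$;
\item $Q\cap K=\emptyset$, which has probability at most $e^{-T/16}=e^{-4\Delta}$; and
\item $Q$ cannot be covered by $10T$ patches, which has probability at most $e^{-2T}$.
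\end{itemize}
These probabilities sum to less than one, so we can fix $Q$ such that none of the events occurs. Then $\sum_{i\in I_p}D_i\le 54\Delta L$.

For each $i\in I_p$, take a path of $H\setminus X_i$ from $Q$ to $B_i$, of length $D_i$, with only its last vertex in $B_i$, and delete that vertex. Let $P$ be the union of $Q$ and the vertex sets of these paths.
By \ref{capacity}, the number of patches needed to cover $P$ is at most $640\Delta+54\Delta L+\Delta\le 695\Delta L$. This proves (2).

\step{3}{There is a connected set $C\subseteq K$ that meets $P$, with $\beta(X\cup C)>\beta(X)+\eta$ and $\capa(C)\le\kappa/4+8/d$.}
Number $K$ as $v_1,v_2,\ldots$ such that $v_1\in P$ and each set $C_r=\{v_1,\ldots,v_r\}$ is connected, and let $C_0=\emptyset$. Since $\beta(X\cup K)\ge\beta(X)+1/16$, there is a least $r\ge 1$ with
$\beta(X\cup C_r)>\beta(X)+\eta$. By the second statement of \ref{compare}, applied with $Y=X\cup C_{r-1}$, we have $\capa(C_{r-1})\le 32\eta=\kappa/4$. The vertex $v_r$ belongs to a patch, and so
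we may take $C=C_r$, by \ref{capacity}. This proves (3).

\medskip
Let $B_p=P\cup C$. This set is connected and disjoint from $X$, and
$$\capa(B_p)\le\frac{\kappa}{4}+\frac{8\cdot 696\,\Delta L}{d}\le\frac1{64n}+\frac{5568}{120000\,n}\le\frac1{16n}=\kappa .$$
So adding $B_p$ gives a partial model. Its value is at least $\beta(X\cup C)-\eta(|I|+1)$, which is greater than $\beta(X)-\eta|I|$ by (3), a contradiction. This proves \ref{framethm2}.~\bbox

\section{Connected positive supports}

It remains to prove \ref{lambda}. To {\em double} a vertex $v$ is to replace it by two adjacent vertices, each adjacent to all the former neighbours of $v$. We need a theorem of Curticapean and Xia~\cite{CX}:

\begin{thm}\label{ring}
If a graph is obtained from a plane graph by doubling, in turn, each vertex incident with the infinite region, then it has no $K_8$ minor.
\end{thm}

Fix $k\ge 1$, let $e_1,\ldots,e_k$ be the standard basis of $\R^k$, and let $E_j$ be the span of $e_1,\ldots,e_j$. For $0\le j\le k$, a {\em $j$-network} consists of a graph drawn in a closed disc; distinct vertices
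$s_1,\ldots,s_j,t_1,\ldots,t_m$ on the boundary, in this cyclic order, with $s_1,\ldots,s_j$ pairwise nonadjacent; and a vector $w(v)\in E_j$ for each vertex $v$ other than $s_1,\ldots,s_j$.
Its {\em output} is the sequence $w(t_1),\ldots,w(t_m)$. Given $x\in\R^k$, we say $s_i$ is {\em live} if $x_i\ne 0$, and any other vertex $v$ is {\em live} if $w(v)\cdot x>0$.
The network is {\em sound} if for every $x\in\R^k$, the set of live vertices is empty or connected.

\begin{thm}\label{network}
For $0\le j\le k$, every nonempty finite sequence of vectors in $E_j$ is the output of a sound $j$-network.
\end{thm}
\Proof
We use induction on $j$. For $j=0$, isolated vertices with zero vectors will do. Let $j\ge 1$, and let $y_1,\ldots,y_m\in E_j$.

\step{1}{There are multiples $z_1,\ldots,z_m$ of $e_j$, and vectors $z_{m+1},\ldots,z_{2m}\in E_{j-1}$, such that $y_i=\sum_{r=0}^m\binom mr z_{i+r}$ for $1\le i\le m$.}
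In these equations, the coefficients of $z_1,\ldots,z_m$ form an upper triangular matrix with unit diagonal, and those of $z_{m+1},\ldots,z_{2m}$ form a lower triangular matrix with unit diagonal.
So we can use the first $m$ vectors to solve for the $j$th coordinate, and the last $m$ to solve for the others. This proves (1).

\medskip
By the inductive hypothesis there is a sound $(j-1)$-network with output
$$e_1,-e_1,\ldots,e_{j-1},-e_{j-1},\ z_{m+1},\ldots,z_{2m}.$$
Call the corresponding boundary vertices $q_1,\ldots,q_{2j-2}$ and $v_{0,m+1},\ldots,v_{0,2m}$. Add a vertex $s_j$ adjacent to $q_1,\ldots,q_{2j-2}$, and add vertices $v_{0,1},\ldots,v_{0,m}$ adjacent to $s_j$,
with $w(v_{0,i})=z_i$. This can be drawn in a larger disc with $s_1,\ldots,s_j,v_{0,1},\ldots,v_{0,2m}$ on the boundary in order. Next, for $r=1,\ldots,m$ and $1\le i\le 2m-r$, add a vertex $v_{r,i}$
adjacent to $v_{r-1,i}$ and $v_{r-1,i+1}$, and give it the sum of their vectors. The result can be drawn in a disc with $s_1,\ldots,s_j,v_{m,1},\ldots,v_{m,m}$ on the boundary in order.
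By (1), it is a $j$-network with output $y_1,\ldots,y_m$.

Let $x\in\R^k$. If $r\ge 1$ and $v_{r,i}$ is live, then so is one of $v_{r-1,i},v_{r-1,i+1}$. If $i\le m$ and $v_{0,i}$ is live, then so is $s_j$. Hence every live vertex is joined by a path of live vertices
either to $s_j$ or to the old network. The live vertices of the old network, if there are any, form a connected set. In that case $x_i\ne 0$ for some $i<j$, and so one of the neighbours $q_1,\ldots,q_{2j-2}$ of $s_j$ is live.
Thus the new network is sound. This proves \ref{network}.~\bbox

\noindent{\bf Proof of \ref{lambda}.}\ \
Take a sound $k$-network, and let $G$ be obtained by doubling each of $s_1,\ldots,s_k$. By \ref{ring}, $G$ has no $K_8$ minor. Give the two vertices that replace $s_i$ the vectors $e_i$ and $-e_i$.
The functions $f_x(v)=w(v)\cdot x$, for $x\in\R^k$, form a space of dimension $k$. Let $x\ne 0$. If $s_i$ is live then $f_x$ is positive on exactly one of the two vertices that replace it, and otherwise it is positive on neither.
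So the subgraph of $G$ induced on $\{v:f_x(v)>0\}$ is isomorphic to the subgraph of the network induced on the live vertices, which is non-null and connected. Hence $\lambda(G)\ge k$. This proves \ref{lambda}.~\bbox

\end{document}
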